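\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rk}{\operatorname{rank}_{\mathrm{psd}}}
\newcommand{\xc}{\operatorname{xc}}

\begin{document}

\title{Semidefinite extension complexity of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a convex polygon with $n$ vertices. Let $\rk(P)$ denote the least $k$ such that $P$ is a linear image of an affine slice of the cone of $k\times k$ positive semidefinite matrices. We prove that $\rk(P)\le Cn^{1/4}$ for an absolute constant $C$. This matches the lower bound of Gouveia, Robinson and Thomas for generic polygons and improves the upper bound $O(n^{2/3})$ that follows from the work of Shitov. It yields, up to a constant factor, the largest positive semidefinite rank of a nonnegative matrix of rank three and of given size.
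\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\R^d$ be a polytope. A {\it semidefinite lift} of $P$ of size $k$ is a description of $P$ as a linear image of an affine slice of the cone of real positive semidefinite $k\times k$ matrices. The least possible size is the {\it semidefinite extension complexity}, or {\it psd rank}, of $P$ and is denoted by $\rk(P)$. Allowing only diagonal matrices gives the {\it linear extension complexity} $\xc(P)$. Thus $\rk(P)\le\xc(P)$, and both numbers are at most the number of vertices of $P$. See \cite{FGPRT} for a survey.

The first nontrivial case is $d=2$. Special polygons can have very small lifts: the regular $n$-gon has a linear lift of size $O(\log n)$ (\cite{BN}, \cite{FRT}). The problem we consider is to find the order of growth of the largest psd rank of an $n$-gon.

Lower bounds come from counting parameters. A polygon is called {\it generic} if the coordinates of its vertices are algebraically independent over $\mathbb Q$. Fiorini, Rothvo\ss\ and Tiwary \cite{FRT} proved that a generic $n$-gon satisfies $\xc(P)\ge\sqrt{2n}$. A semidefinite lift of size $k$ depends on at most $k^4$ parameters, and in 2013 Gouveia, Robinson and Thomas (\cite{GRT}, Theorem 2.1) proved that a generic $n$-gon satisfies
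\begin{equation}\label{lower}
(2n)^{1/4}\le\rk(P).
\end{equation}
Bri\"et, Dadush and Pokutta \cite{BDP} obtained the lower bound $\Omega((n/\log n)^{1/4})$ for certain lattice polygons with small coordinates.

In the opposite direction, it was shown in \cite{GRT} that $\rk(P)\le4\lceil n/6\rceil$ for all $n$-gons. Later improvements came from linear lifts. Shitov \cite{Sh} proved that $\xc(P)\le147\,n^{2/3}$, which is the best published bound known to us for $\rk(P)$ as well. Kwan, Sauermann and Zhao \cite{KSZ} proved that $\xc(P)\le24\sqrt n$ when the vertices lie on a circle. In the recent \cite{BHKL} a linear lift of size $O(\sqrt n)$ is found for the Minkowski sum of $P$ with a suitable second polygon. By \cite{FRT}, no argument that passes through linear lifts can go below $\sqrt n$. We will show that the parameter count gives the right answer:

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every convex polygon $P$ with $n$ vertices satisfies $\rk(P)\le Cn^{1/4}$.
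\end{theorem}

The psd rank is also defined for nonnegative matrices (see the next section). Together with \eqref{lower} and \cite{FRT}, Theorem \ref{main} has the following consequences.

\begin{corollary}\label{cor}\
\begin{itemize}
\item[(i)] Every generic $n$-gon has psd rank $\Theta(n^{1/4})$. In particular it satisfies $\xc(P)=\Omega(\rk(P)^2)$.
\item[(ii)] For $p,q\ge3$, the largest psd rank of a nonnegative $p\times q$ matrix of rank three is $\Theta(\min\{p,q\}^{1/4})$.
\end{itemize}
\end{corollary}

We deduce Theorem \ref{main} from a statement about a positive fraction of the polygon. Number the vertices $1,\dots,n$ counterclockwise, give the number $y$ to the edge from vertex $y$ to vertex $y+1$, and let $S(x,y)$ be the slack of vertex $x$ in the inequality of edge $y$.

\begin{theorem}\label{tech}
There are absolute constants $c_0\ge1$, $C_0$ and $K_0$ with the following property. Let $K\ge K_0$ be an integer and let $P$ be a convex polygon with $n\ge c_0K^{160}$ vertices. Then there is a set $X\subset\{1,\dots,n\}$, which is a disjoint union of $K^{152}$ intervals of length $K^8$, such that the restriction of $S$ to $X\times X$ has psd rank at most $C_0K^{40}$.
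\end{theorem}

The proof of Theorem \ref{tech} is in Section 5. We arrange $X$ in a tree of nested arcs and pass from one level of the tree to the next. At each level we have a matrix which agrees with $S$ inside each arc, and which exceeds a matrix of rank three by a multiple of a weighted Hamming distance between the addresses of the arcs. This multiple is large enough to absorb the errors made so far, and small enough to be absorbed at the next level. The absorption is carried out in Section 3, the only place where semidefinite matrices do more than diagonal ones. The arcs are chosen in Section 4. No regularity is assumed of $P$, so its edges and angles may have arbitrarily different orders of magnitude. We control them by cross-ratios and determinants, which do not depend on these scales.

Two features of the argument come from the linear case. Finding a large subset of the vertices with a small lift, and then removing it, is the strategy of \cite{Sh}. Letting many well separated arcs share the same factors, after rescaling, is the method of \cite{Sh} and \cite{KSZ}. We have not tried to optimize the constant $C$, and the value given by our proof is very large.

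\section{Notation and definitions}

We write $[K]=\{1,\dots,K\}$. The symbol $\chi(e\ne e')$ stands for $1$ if $e\ne e'$ and for $0$ otherwise. Matrices are viewed as functions $M(x,y)$ of a row $x$ and a column $y$. All inequalities between matrices are entrywise, and so are all products, with the exception of $AMB$ in Lemma \ref{rules}. If $U$ is a function of the row and $V$ a function of the column, then $UV$ is the matrix $U(x)V(y)$. The constants in $O(\cdot)$ are absolute.

\begin{definition}
The {\it psd rank} $\rk(M)$ of a nonnegative matrix $M$ is the least $k$ for which there are positive semidefinite $k\times k$ matrices $A_x$, $B_y$ with $M(x,y)=\operatorname{tr}(A_xB_y)$ for all $x,y$.
\end{definition}

The link with lifts is the following extension of a theorem of Yannakakis \cite{Y}.

\begin{theorem}[\cite{FMPTW}, \cite{GPT}]
The psd rank of a polytope equals the psd rank of its slack matrix.
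\end{theorem}

The next three lemmas are standard.

\begin{lemma}\label{rules}
Let $M$ and $M'$ be nonnegative matrices of the same format.
\begin{itemize}
\item[(1)] $\rk(M^T)=\rk(M)$, and $\rk(AMB)\le\rk(M)$ whenever $A$ and $B$ are nonnegative matrices.
\item[(2)] $\rk(M+M')\le\rk(M)+\rk(M')$.
\item[(3)] The entrywise product satisfies $\rk(MM')\le\rk(M)\rk(M')$.
\end{itemize}
\end{lemma}
\begin{proof}
Take nonnegative combinations, direct sums and tensor products of the factors, respectively.
\end{proof}

We will use these rules without comment. They show that the psd rank does not increase when rows or columns are deleted, repeated or rescaled, that it is at most the number of distinct columns, and that it is at most the sum of the psd ranks of the blocks in any block decomposition. The identity
\begin{equation}\label{two}
1+\alpha\beta=\tfrac12(1+\alpha)(1+\beta)+\tfrac12(1-\alpha)(1-\beta)
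\end{equation}
shows that $1+\alpha(x)\beta(y)$ is a sum of two nonnegative matrices of rank at most one if $|\alpha|,|\beta|\le1$.

\begin{lemma}[Auerbach]\label{auer}
A real matrix $M$ of rank at most $r$ has $r$ columns, not necessarily distinct, of which every column is a linear combination with coefficients in $[-1,1]$. In particular, if $|M|\le1$ then $M=\sum_{i=1}^r\alpha_i(x)\beta_i(y)$ with $|\alpha_i|,|\beta_i|\le1$.
\end{lemma}
\begin{proof}
Among the bases of the column space which consist of columns, take one of largest volume, and apply Cramer's rule.
\end{proof}

\begin{lemma}[see \cite{GRT}, Section 3]\label{hull}
The matrix of values of finitely many affine functions, nonnegative on a polygon $Q$, at finitely many points of $Q$ has psd rank at most $\rk(Q)$. Consequently a nonnegative matrix of rank at most three with $m$ rows has psd rank at most $2$, or at most $\rk(Q)$ for some polygon $Q$ with at most $m$ vertices.
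\end{lemma}
\begin{proof}
The points are convex combinations of vertices and the functions are nonnegative combinations of the slack functions of the edges. For the second claim, rescale the nonzero rows to have sum $1$ and take their convex hull. This is a point, a segment or a polygon.
\end{proof}

\section{Perturbations of a weighted Hamming distance}

In this section we show that a weighted Hamming distance can absorb certain matrices of arbitrary sign at the cost of a fourth root. Throughout the section $K\ge2$ is an integer and $\mu=K^{3/5}$.

We start by storing up to $k^2$ arbitrary numbers in a diagonally dominant matrix of size $2k$. A similar use of off-diagonal entries appears in the factorization of derangement matrices in \cite{FGPRT}.

\begin{lemma}\label{store}
Let $N\le k$, and let $T$ be a real matrix with $|T|\le1$ whose columns are indexed by the pairs $(p,r)\in\Z/k\times[N]$. Suppose that each row $x$ has a color $e(x)\in[K]$, that each $p$ has a color $e'(p)\in[K]$, and that $T(x,(p,r))=0$ whenever $e(x)=e'(p)$. Then
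$$\rk\bigl(T+K^2N\,\chi(e\ne e')\bigr)\le4k.$$
\end{lemma}
\begin{proof}
Let $\{u_p,v_p\}_{p\in\Z/k}$ be the standard basis of $\R^{2k}$. Fix a row $x$ and put $\delta_p=(e(x)-e'(p))^2\le K^2$. Define a symmetric matrix $A_x$ as follows. Its diagonal entries at all $v_p$, and at those $u_p$ with $\delta_p=0$, are $N/2$. If $\delta_p\neq0$, its diagonal entry at $u_p$ and its entry at $(u_p,v_{p+r})$ for $r\in[N]$ are
$$\frac{K^2N}{\delta_p}-\frac N2\qquad\text{and}\qquad\frac{T(x,(p,r))}{2\delta_p}.$$
The entries not determined by these rules and by symmetry are zero. Every diagonal entry is at least $N/2$, and every row has at most $N$ other nonzero entries, each of absolute value at most $1/2$. Hence $A_x$ is positive semidefinite. With $z=u_p+v_{p+r}$ we have
$$\delta_p\cdot z^TA_xz=T(x,(p,r))+K^2N\,\chi(e(x)\ne e'(p)).$$
The matrix with entries $z^TA_xz$ has psd rank at most $2k$. The matrix with entries $\delta_p$ has psd rank at most $2$, because $\delta_p=\langle(1,e(x)),(e'(p),-1)\rangle^2$.
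\end{proof}

For words $a,a'\in[K]^g$ we set
\begin{equation}\label{dist}
D(a,a')=\sum_{i=1}^g\mu^{i-1}\chi(a_i\ne a'_i).
\end{equation}
Each summand has $K$ distinct columns, so $\rk(D)\le gK$.

In the next proof we change one letter at a time, and let each difference be handled by the side on which it takes fewer values. This is reminiscent of the cube schemes for private information retrieval in \cite{CGKS}.

\begin{proposition}\label{gadget}
Let $j,g,s$ be nonnegative integers with $j+g\le4s$ and $s\ge3j+13$. Let $\varepsilon\colon[K]^g\times[K]^j\to[-1,1]$ be any function. Then the matrix
$$G_\varepsilon\bigl(a,(a',b)\bigr)=2D(a,a')+\varepsilon(a',b)-\varepsilon(a,b),$$
with rows $a\in[K]^g$ and columns $(a',b)\in[K]^g\times[K]^j$, is nonnegative and has psd rank at most $5gK^s$.
\end{proposition}
\begin{proof}
Let $a^{(i)}=(a'_1,\dots,a'_i,a_{i+1},\dots,a_g)$ and let
$$T_i=\tfrac12\bigl(\varepsilon(a^{(i)},b)-\varepsilon(a^{(i-1)},b)\bigr),\qquad G_i=T_i+\mu^{i-1}\chi(a_i\ne a'_i).$$
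Then $G_\varepsilon=2\sum_{i=1}^gG_i$. We have $|T_i|\le1$, and $T_i=0$ when $a_i=a'_i$, so $G_i\ge0$. Moreover $G_i$ depends on the column only through $(b,a'_1,\dots,a'_i)$, and on the row only through $(a_i,\dots,a_g)$. Put $k=K^s$. It is enough to prove that $\rk(G_i)\le5k$.

If $j+i\le s$, then $G_i$ has at most $k$ distinct columns and we are done. Assume that $j+i>s$ and put $N=K^{\min\{j+i-s,\,s\}}$.

If $j+i\le2s$, we let $p$ encode $s$ of the $j+i$ letters of $(b,a'_1,\dots,a'_i)$, among them $a'_i$, and we let $r$ encode the others. Lemma \ref{store}, with colors $a_i$ and $a'_i$, gives
\begin{equation}\label{piece}
\rk\bigl(T_i+K^2N\,\chi(a_i\ne a'_i)\bigr)\le4k.
\end{equation}
If $j+i>2s$, then $N=k$ and the word $(a_i,\dots,a_g)$ has $g-i+1\le2s$ letters. We pad it with dummy letters and apply Lemma \ref{store} to the transpose of $T_i$. This gives \eqref{piece} again.

It remains to check that $\mu^{i-1}\ge K^2N$, for then $G_i$ is the sum of the matrix in \eqref{piece} and a nonnegative multiple of $\chi(a_i\ne a'_i)$. The required inequality is
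$$\tfrac35(i-1)\ge2+\min\{j+i-s,\,s\}.$$
The left side minus the right side is smallest at $i=2s-j$, where it equals $(s-3j-13)/5\ge0$.
\end{proof}

\begin{corollary}\label{absorb}
Let $g\le152$ and let $R$ be a real matrix of rank at most $r$ with $|R|\le1$. Suppose that each row carries a word $a\in[K]^g$, that each column carries a word $a'\in[K]^g$, and that each word is carried by some column. If $R$ vanishes whenever $a=a'$, then for every $\lambda\ge2r^2$ the matrix $R+\lambda D$ is nonnegative and has psd rank $O(r^2K^{38})$.
\end{corollary}
\begin{proof}
By Lemma \ref{auer} we can write $R=\sum_{i=1}^r\alpha_i(x)\beta_i(y)$ with $|\alpha_i|,|\beta_i|\le1$. By the same lemma, for each word $a'$ there are columns $y(a',1),\dots,y(a',r)$ carrying $a'$ such that
$$R(x,y)=\sum_{t=1}^r\gamma_t(y)R(x,y(a',t)),\qquad|\gamma_t(y)|\le1,$$
for every column $y$ carrying $a'$. If $x$ carries $a$, then $R(x,y(a,t))=0$. Hence, with $\varepsilon_{it}(a)=\beta_i(y(a,t))$,
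$$R(x,y)=\sum_{i,t}\alpha_i(x)\gamma_t(y)\bigl(\varepsilon_{it}(a')-\varepsilon_{it}(a)\bigr).$$
Therefore
$$R+2r^2D=\sum_{i,t}\left(\frac{1+\alpha_i\gamma_t}2\,G_{\varepsilon_{it}}+\frac{1-\alpha_i\gamma_t}2\,G_{-\varepsilon_{it}}\right).$$
Now use \eqref{two} and Proposition \ref{gadget} with $j=0$ and $s=38$, and add $(\lambda-2r^2)D$.
\end{proof}

\section{Cross-ratios and the choice of the arcs}

In this section we find many arcs of the polygon and a matrix of rank one which lies above the slack matrix inside each arc and far below it between different arcs. Throughout the section $P$ is a convex $n$-gon, indices of vertices and edges are read modulo $n$, and an {\it interval} is a nonempty set of consecutive integers in $\{1,\dots,n\}$. We write $[x,x')=\{x,\dots,x'-1\}$.

Let $p_1,\dots,p_n\in\{1\}\times\R^2$ be the vertices in counterclockwise order, and let $\ell_y=p_y\times p_{y+1}$. We take as slack matrix
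$$S(x,y)=p_x\cdot\ell_y=\det(p_y,p_{y+1},p_x).$$
It is nonnegative of rank three, and it vanishes exactly when $x\in\{y,y+1\}$. Note that $\ell_{y-1}\times\ell_y$ is a positive multiple of $p_y$. The Binet--Cauchy identity gives
$$S(x,y)S(x+1,y+1)-S(x,y+1)S(x+1,y)=\ell_x\cdot(\ell_y\times\ell_{y+1})\ge0.$$
It follows that
\begin{equation}\label{monge}
S(x,y)S(x',y')\ge S(x,y')S(x',y)\qquad\text{if }x<x'\le y<y'<x+n.
\end{equation}
Indeed, if the right side is not zero, then all entries in the rows $x,\dots,x'$ and columns $y,\dots,y'$ are positive, and we can multiply the inequalities for adjacent rows and columns.

\begin{definition}
If the cyclic distance between $x$ and $y$ is at least $3$, let
$$\nu(x,y)=\log\frac{S(x,y)S(x+1,y+1)}{S(x,y+1)S(x+1,y)}\ge0.$$
Otherwise let $\nu(x,y)=\infty$. For sets of indices $I,J$ let $\nu(I,J)=\sum_{x\in I,\,y\in J}\nu(x,y)$.
\end{definition}

The sum over a rectangle telescopes. If $x<x'$ and $y<y'$, then
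\begin{equation}\label{cross}
\nu([x,x'),[y,y'))=\log\frac{S(x,y)S(x',y')}{S(x,y')S(x',y)}
\end{equation}
whenever the left side is finite.

We need two lemmas. The first says that an average arc has large cross-ratios with only a bounded number of other arcs. It rests on the following result.

\begin{theorem}[Capoyleas and Pach \cite{CP}]\label{cp}
A straight-line graph on $t$ points in convex position without $k+1$ pairwise crossing edges has at most $2kt$ edges.
\end{theorem}

\begin{lemma}\label{count}
If $I_1<\dots<I_t$ is a partition of $\{1,\dots,n\}$ into intervals, then
$$\sum_{i,j=1}^t\min\{4,\nu(I_i,I_j)\}\le544\,t.$$
\end{lemma}
\begin{proof}
Call the ordered pair $(i,j)$ {\it heavy} if $\nu(I_i,I_j)>4$. We first show that there are at most $17t$ heavy pairs.

Suppose that $(i_1,j_1),\dots,(i_5,j_5)$ are heavy and $i_1<\dots<i_5<j_1<\dots<j_5$. Let $x_0,x_1,x_2$ be the first elements of $I_{i_2},I_{i_3},I_{i_4}$, and let $x_3=1+\max I_{i_4}$. Define $y_0,\dots,y_3$ from $I_{j_2},I_{j_3},I_{j_4}$ in the same way. The sets $[x_0,x_3)$ and $[y_0,y_3)$ are separated by two intervals on each side. So the numbers
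$$\nu_{uv}=\nu([x_{u-1},x_u),[y_{v-1},y_v)),\qquad1\le u,v\le3,$$
are finite, and $\nu_{uu}>4$. By \eqref{cross}, after rescaling rows and columns, the matrix $(S(x_i,y_j))_{0\le i,j\le3}$ has entries $\exp\bigl(\sum_{u\le i,\,v\le j}\nu_{uv}\bigr)$. The term of its determinant given by a permutation $\sigma$ has absolute value
$$\exp\Bigl(\sum_{u,v}\nu_{uv}\cdot\#\{i\ge u:\sigma(i)\ge v\}\Bigr).$$
Each of these cardinalities is largest for the identity. If $\sigma$ is not the identity, then one of those with $u=v$ is strictly smaller. Thus each of the other $23$ terms is at most $e^{-4}$ times the diagonal term. Since $23e^{-4}<1$, the determinant is not zero, which is impossible because $S$ has rank three.

By Theorem \ref{cp} with $k=4$, there are at most $8t$ heavy pairs with $i<j$. The same argument applies to the pairs with $i>j$, and there are $t$ pairs with $i=j$. This proves the bound $17t$.

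We now use induction on $t$, the case $t=1$ being clear. For $t\ge2$, merge consecutive intervals in pairs to obtain a partition into $t'=\lceil t/2\rceil\le2t/3$ intervals. A pair of the new partition which is not heavy contributes to the new sum exactly what its parts contribute to the old one. The parts of a heavy pair contribute at most $16$. Hence the old sum is at most $544t'+16\cdot17t'\le544t$.
\end{proof}

The second lemma bounds the slack inside three disjoint arcs by a determinant.

\begin{lemma}\label{three}
Let $W_1<W_2<W_3$ be disjoint intervals and let $x_i,y_i\in W_i$. Suppose that $x_i>y_i$ for all $i$, or that $x_i\le y_i$ for all $i$. Then
$$\prod_{i=1}^3S(x_i,y_i)\le\bigl|\det(p_{x_1},p_{x_2},p_{x_3})\det(\ell_{y_1},\ell_{y_2},\ell_{y_3})\bigr|.$$
\end{lemma}
\begin{proof}
A reflection of the plane renumbers the vertices by $x\mapsto-x$ and the edges by $y\mapsto-y-1$. So in both cases we may assume that
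\begin{equation}\label{order}
y_1<x_1\le y_2<x_2\le y_3<x_3\le y_1+n.
\end{equation}
We may also assume that the three entries $S(x_i,y_i)$ are positive. Put
$$F=\frac{\det(p_{x_1},p_{x_2},p_{x_3})\det(\ell_{y_1},\ell_{y_2},\ell_{y_3})}{\prod_iS(x_i,y_i)}=\frac{\det(S(x_i,y_j))}{\prod_iS(x_i,y_i)}.$$

Suppose that $x_3<y_1+n$ and replace $y=y_1$ by $y-1$. This preserves \eqref{order} and the positivity of $S(x_1,y_1)$. We claim that it does not increase $F$. As a function of $y$, the number $F$ is a positive multiple of $(\ell_y\cdot w)/(\ell_y\cdot p_{x_1})$, where $w=\ell_{y_2}\times\ell_{y_3}$. We have
$$(\ell_y\cdot w)(\ell_{y-1}\cdot p_{x_1})-(\ell_{y-1}\cdot w)(\ell_y\cdot p_{x_1})=(\ell_{y-1}\times\ell_y)\cdot(p_{x_1}\times w).$$
This is a positive multiple of
$$(p_y\times p_{x_1})\cdot w=S(y,y_2)S(x_1,y_3)-S(y,y_3)S(x_1,y_2),$$
which is nonnegative by \eqref{monge}. The claim follows.

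By cyclic symmetry we can lower $y_2$ and $y_3$ in the same way. We arrive at $y_1=x_3-n$, $y_2=x_1$, $y_3=x_2$. Then $S(x_1,y_2)=S(x_2,y_3)=S(x_3,y_1)=0$, so that
$$\det(S(x_i,y_j))=\prod_iS(x_i,y_i)+S(x_1,y_3)S(x_2,y_1)S(x_3,y_2).$$
Thus $F\ge1$ at the end, and hence also at the beginning.
\end{proof}

We can now choose the arcs. The functions $U^+,V^+$ in the statement will come from the level above.

\begin{proposition}\label{arcs}
For every $\eta\in(0,1)$ there are integers $\kappa$ and $K_1$ with the following property. Let $K\ge K_1$, let $A$ be an interval whose length is a multiple of $\kappa K$, and let $U^+,V^+$ be positive functions on $A$ with $S\le U^+V^+$ on $A\times A$. Cut $A$ into $\kappa K$ intervals of equal length. Then there are $K$ of them, $W_1,\dots,W_K$, and positive functions $U,V$ on their union, such that:
\begin{itemize}
\item[(i)] $S\le UV$ on each $W_d\times W_d$.
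\item[(ii)] If $d\ne d'$, then on $W_d\times W_{d'}$ we have $UV\le\eta S$, and $R_0\le S\le(1+\eta)R_0$ for some positive matrix $R_0$ of rank one.
\item[(iii)] $2K^{3/5}U\le U^+$ and $V\le V^+$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix $\eta_0\in(0,1/2)$ with $23\eta_0^{2/3}\le\eta$ and $e^{\eta_0}\le1+\eta$. Let $c=5000$, let $q=4(c+1)^2+1$, and let $c'$ be an integer with $c'\ge8(c/\eta_0+1)$. We take $\kappa=qc'$. We call the $\kappa K$ intervals {\it windows}, and we group them into $t=c'K$ {\it cells}, each made of $q$ consecutive windows. Let $z_I$ be the first element of the cell $I$.

\smallskip
{\it Step 1: choice of the cells.} For a cell $I$ put
$$\deg I=\sum_J\bigl(\min\{4,\nu(I,J)\}+\min\{4,\nu(J,I)\}\bigr),$$
where $J$ runs over all cells. Lemma \ref{count}, applied to the cells and the at most two intervals outside $A$, gives $\sum_I\deg I\le1088(t+2)\le2176t$. So at least $t/2$ cells have $\deg I\le c$. Join two such cells $I\ne J$ if $\nu(I,J)>\eta_0$ or $\nu(J,I)>\eta_0$. This graph has maximum degree at most $c/\eta_0$. Hence it has an independent set $\mathcal I$ of $4K$ cells.

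For distinct $I,J\in\mathcal I$ the matrix $S$ is positive on $I\times J$, and \eqref{cross} gives
\begin{equation}\label{hat}
1\le\widehat S(x,y):=\frac{S(x,y)S(z_I,z_J)}{S(x,z_J)S(z_I,y)}\le e^{\nu(I,J)}\qquad(x\in I,\ y\in J).
\end{equation}
This proves the assertion about $R_0$ in (ii), for any windows in these cells.

\smallskip
{\it Step 2: the weights.} For distinct $I,J\in\mathcal I$ and $x,y\in I$ define the positive numbers
\begin{align*}
u_{I,J}(x)&=S(x,z_J)\left(\max_{x_1,x_2,x_3\in I}\frac{|\det(p_{x_1},p_{x_2},p_{x_3})|}{\prod_iS(x_i,z_J)}\right)^{1/3},\\
v_{I,J}(y)&=S(z_J,y)\left(\max_{y_1,y_2,y_3\in I}\frac{|\det(\ell_{y_1},\ell_{y_2},\ell_{y_3})|}{\prod_iS(z_J,y_i)}\right)^{1/3}.
\end{align*}
Let $x\in I$ and $y\in J$. Multiplying the two determinants, we obtain
$$u_{I,J}(x)\,v_{J,I}(y)=\frac{S(x,y)}{\widehat S(x,y)}\,\Delta^{1/3},$$
where $\Delta$ is the largest absolute value of a $3\times3$ minor of $\widehat S$ on $I\times J$. Write $\nu=\nu(I,J)\le1/2$. Subtracting the first row of a minor from the other two and using \eqref{hat}, we get $\Delta\le6e^\nu(e^\nu-1)^2\le27\nu^2$. Therefore
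\begin{equation}\label{uv}
u_{I,J}(x)\,v_{J,I}(y)\le3\nu(I,J)^{2/3}S(x,y).
\end{equation}

Next we show that, for fixed $I$, only a bounded number of the functions $u_{I,J}$ are essentially different. Give $J\in\mathcal I\setminus\{I\}$ the label
$$\Bigl\lfloor\sum_{J'<J}\min\{4,\nu(I,J')\}\Bigr\rfloor,$$
where $J'$ runs over all cells to the left of $J$, possibly including $I$. There are at most $c+1$ labels. If $J_1<J_2$ have the same label, then $\nu(I,[z_{J_1},z_{J_2}))<1$. By \eqref{cross}, the quotient $S(x,z_{J_1})/S(x,z_{J_2})$ then varies by a factor of at most $e$ as $x$ runs over $I$. It follows that each of $u_{I,J_1}$, $u_{I,J_2}$ is at most $e$ times the other.

Choose one cell $J$ for each label that occurs, and define $U$ on $I$ as the minimum of the corresponding functions $u_{I,J}$. Then $U\le e\,u_{I,J}$ for all $J\in\mathcal I\setminus\{I\}$. In the same way, using $\nu(J',I)$, we define $V$ on $I$ as the minimum of at most $c+1$ of the functions $v_{I,J}$, with $V\le e\,v_{I,J}$ for all such $J$. Since $3e^2<23$, inequality \eqref{uv} gives
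\begin{equation}\label{far}
UV\le23\,\nu(I,J)^{2/3}S\qquad\text{on }I\times J
\end{equation}
for distinct $I,J\in\mathcal I$. This proves the rest of (ii).

\smallskip
{\it Step 3: choice of the windows.} Fix $I\in\mathcal I$. If (i) fails on a window $W\subset I$, then there are $x,y\in W$ with
$$S(x,y)>u_{I,J}(x)\,v_{I,J'}(y)$$
for one of at most $(c+1)^2$ pairs $(J,J')$. Suppose that this happens for three windows, with witnesses $(x_i,y_i)$, with the same pair $(J,J')$, and with the same answer to the question whether $x_i>y_i$. The definitions of $u_{I,J}$ and $v_{I,J'}$ give
$$\prod_iS(x_i,y_i)>\prod_iu_{I,J}(x_i)\prod_iv_{I,J'}(y_i)\ge\bigl|\det(p_{x_1},p_{x_2},p_{x_3})\det(\ell_{y_1},\ell_{y_2},\ell_{y_3})\bigr|,$$
contrary to Lemma \ref{three}. So (i) fails on at most $4(c+1)^2<q$ windows of $I$. Let $W_I\subset I$ be a window on which it holds.

\smallskip
{\it Step 4: comparison with $U^+$ and $V^+$.} Let $\alpha_I$ and $\beta_I$ be the maxima of $U/U^+$ and $V/V^+$ on $W_I$. By \eqref{far} and the hypothesis $S\le U^+V^+$, we have $\alpha_I\beta_J\le23\,\nu(I,J)^{2/3}$ for $I\ne J$. Since $\deg I\le c$, this gives
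$$\sum_{I\ne J}(\alpha_I\beta_J)^{3/2}\le23^{3/2}\cdot4Kc.$$
Let $\alpha$ be the $K$-th largest of the $\alpha_I$, and let $\beta$ be the $K$-th largest of the $\beta_I$. At least $K(K-1)$ terms of the sum are at least $(\alpha\beta)^{3/2}$. Thus $\alpha\beta=O(K^{-2/3})$, and so $\alpha\beta\le\frac12K^{-3/5}$ if $K_1$ is large enough.

At least $2K$ cells of $\mathcal I$ satisfy both $\alpha_I\le\alpha$ and $\beta_I\le\beta$. We keep the windows $W_I$ of $K$ of them, and we replace $U,V$ by $\beta U$, $V/\beta$. The product $UV$ is unchanged, and (iii) holds.
\end{proof}

\section{The inductive step, from level $l$ to level $l+1$}

In this section we combine the two previous ones and prove the theorems of the Introduction. Throughout the section
$$h=152,\qquad\Lambda=10^6,\qquad\eta=10^{-8},\qquad\mu=K^{3/5}.$$
We let $\kappa$ and $K_1$ be given by Proposition \ref{arcs} for this $\eta$. We assume that $K\ge K_1$, that $\mu\ge\Lambda$, and that $n\ge\kappa^hK^{160}$.

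We build a tree of intervals from the top. The only {\it block of level $h+1$} is an interval of length $K^8(\kappa K)^h$. On it we take $V_{h+1}=1$ and we let $U_{h+1}$ be the largest entry of $S$. For $l=h,\dots,1$ we apply Proposition \ref{arcs} to each block of level $l+1$, with $U^+=U_{l+1}$ and $V^+=V_{l+1}$. This produces $K$ blocks of level $l$ inside it, together with functions $U_l,V_l$. Part (i) of the proposition is the hypothesis needed for the next application.

There are $K^h$ blocks of level $1$, each of length $K^8$. Let $X$ be their union. From now on all matrices are restricted to $X\times X$. A row $x\in X$ has an address $a=(a_1,\dots,a_h)\in[K]^h$, where $a_l$ is the number of its block of level $l$ within its block of level $l+1$. The address of a column $y\in X$ is denoted by $a'$. So $x$ and $y$ lie in the same block of level $l$ exactly when $a_i=a'_i$ for all $i\ge l$. Note that for $l\le h$
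\begin{equation}\label{grow}
2\mu U_l\le U_{l+1},\qquad V_l\le V_{l+1}.
\end{equation}

On each block of level $l$ the matrix $S/(U_lV_l)$ has rank at most three and entries in $[0,1]$. Apply Lemma \ref{auer} on each block separately. We obtain functions $\alpha_{l,i},\beta_{l,i}\colon X\to[-1,1]$ such that the matrix
$$L_l(x,y)=U_l(x)V_l(y)\sum_{i=1}^3\alpha_{l,i}(x)\beta_{l,i}(y)$$
agrees with $S$ whenever $x$ and $y$ lie in the same block of level $l$. On all of $X\times X$ it has rank at most three and satisfies $|L_l|\le3U_lV_l$. Finally we put
$$D_l=\sum_{i=l}^h\mu^{i-l}\chi(a_i\ne a'_i),\qquad M_l=L_l+\Lambda U_lV_lD_l.$$
Thus $D_l$ is the distance \eqref{dist} between the words $(a_l,\dots,a_h)$ and $(a'_l,\dots,a'_h)$. At the top level $D_{h+1}=0$ and $M_{h+1}=S$.

\begin{proposition}\label{start}
The matrix $M_1$ is nonnegative and has psd rank $O(K^{40})$.
\end{proposition}
\begin{proof}
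We drop the index $l=1$. Identify a column $y$ with the pair $(a',b)$, where $b\in[K]^8$ is its position in its block. Then
$$\frac{M}{UV}=\sum_{i=1}^3\alpha_i(x)\beta_i(a,b)+\sum_{i=1}^3\Bigl(2D+\alpha_i(x)\bigl(\beta_i(a',b)-\beta_i(a,b)\bigr)\Bigr)+(\Lambda-6)D.$$
The column $(a,b)$ lies in the block of $x$. So the first sum equals $S(x,(a,b))$ divided by $U(x)V(a,b)$, and it is nonnegative. It depends on $y$ only through $b$, hence it has psd rank at most $K^8$. The $i$-th term of the second sum is
$$\frac{1+\alpha_i(x)}2\,G_{\beta_i}+\frac{1-\alpha_i(x)}2\,G_{-\beta_i}.$$
It has psd rank $O(K^{40})$ by Proposition \ref{gadget} with $j=8$, $g=152$ and $s=40$. The last term has psd rank at most $hK$.
\end{proof}

\begin{proposition}\label{step}
For $1\le l\le h$ the matrix $M_{l+1}-M_l$ is nonnegative and has psd rank $O(K^{40})$.
\end{proposition}
\begin{proof}
Fix $d,d'\in[K]$, and keep only the rows with $a_l=d$ and the columns with $a'_l=d'$. There are $K^2$ such submatrices, so it is enough to prove the bound $O(K^{38})$ for each of them. Write $U=U_{l+1}$, $V=V_{l+1}$ and $D=D_{l+1}$. Since $D_l=\chi(d\ne d')+\mu D$, we have
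\begin{equation}\label{diff}
M_{l+1}-M_l=R+\Lambda(UV-\mu U_lV_l)D,\qquad R=L_{l+1}-L_l-\Lambda\chi(d\ne d')U_lV_l.
\end{equation}
The matrix $R$ has rank at most $7$. By \eqref{grow} and $\mu\ge\Lambda$, it satisfies $|R|\le7UV$.

Call a pair $(x,y)$ {\it near} if $x$ and $y$ lie in the same block of level $l+1$. We claim that there is a matrix $N$, which is a sum of $16$ nonnegative matrices of rank at most one, such that $0\le N\le112\,UV$ and $N=R$ on all near pairs.

If $d=d'$, a near pair lies in one block of level $l$. There $L_{l+1}=S=L_l$, so we can take $N=0$.

Suppose that $d\ne d'$, and consider the near pairs in one block of level $l+1$. They form a rectangle $W_d\times W_{d'}$ as in Proposition \ref{arcs}(ii). On this rectangle $L_{l+1}=S$, so
$$|R-S|\le(3+\Lambda)U_lV_l\le(3+\Lambda)\eta S.$$
Since also $R_0\le S\le(1+\eta)R_0$, the matrix $E=R/R_0-1$ satisfies $|E|\le1/8$. It has rank at most $8$. By Lemma \ref{auer},
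$$R=\frac{R_0}8\sum_{i=1}^8\bigl(1+\alpha_i(x)\beta_i(y)\bigr)\qquad\text{with }|\alpha_i|,|\beta_i|\le1.$$
By \eqref{two}, on this rectangle $R$ is a sum of $16$ nonnegative matrices of rank at most one. Each of them is at most $7UV$. Hence
$$R(x,y)=7U(x)V(y)\sum_{i=1}^{16}u_i(x)v_i(y)$$
with functions $u_i,v_i$ taking values in $[0,1]$. Doing this in every block of level $l+1$ defines $u_i$ on all our rows and $v_i$ on all our columns. The right side is then defined for all pairs, and we take it as $N$. This proves the claim.

We now rewrite \eqref{diff} as
$$M_{l+1}-M_l=N+\Bigl(R-N+\frac\Lambda2UVD\Bigr)+\Lambda\Bigl(\frac12UV-\mu U_lV_l\Bigr)D.$$
The first term has psd rank at most $16$. For the second, note that $(R-N)/(119\,UV)$ has rank at most $23$, has entries in $[-1,1]$, and vanishes on near pairs. Since $\Lambda/238\ge2\cdot23^2$, Corollary \ref{absorb}, applied to the words $(a_{l+1},\dots,a_h)$, shows that the second term is nonnegative of psd rank $O(K^{38})$. For the third term, we have
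$$\tfrac12UV-\mu U_lV_l=\bigl(\tfrac12U-\mu U_l\bigr)V+\mu U_l(V-V_l),$$
and all factors on the right are nonnegative by \eqref{grow}. So the third term is nonnegative of psd rank at most $2hK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Take $c_0=\kappa^h$. On $X\times X$ we have
$$S=M_{h+1}=M_1+\sum_{l=1}^h(M_{l+1}-M_l).$$
As $h$ is a constant, the result follows from Propositions \ref{start} and \ref{step}.
\end{proof}

\begin{remark}
The exponent $3/5$ in $\mu$ is constrained from both sides. Step 4 of Proposition \ref{arcs} works with any exponent below $2/3$. The method of Proposition \ref{gadget} needs an exponent above $1/2$, since the letter in position about $2s$ requires a weight of about $K^s$. The blocks of level $1$ have length $K^8$ in order to pay for the $K^2$ submatrices in Proposition \ref{step}.
\end{remark}

It remains to pass from the set $X$ to the whole polygon.

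\begin{proof}[Proof of Theorem \ref{main}]
Let $f(n)$ be the largest psd rank of a nonnegative matrix of rank at most three with at most $n$ rows. We prove by induction on $n$ that $f(n)\le Cn^{1/4}$.

Let $K$ be the largest integer with $c_0K^{160}\le n$, and put $\theta=2^{-160}/c_0$. Choose $n_0\ge3$ such that for all $n\ge n_0$
$$K\ge\max\{K_0,2\}\qquad\text{and}\qquad K^{-2}\le\delta:=\tfrac12\bigl(1-(1-\theta)^{1/4}\bigr).$$
Take $C=\max\{n_0,C_0/\delta\}$. For $n<n_0$ we have $f(n)\le n\le Cn^{1/4}$.

Let $n\ge n_0$. By Lemma \ref{hull} and the induction hypothesis, it is enough to bound the psd rank of the slack matrix $S$ of an $n$-gon $P$. Let $X$ be given by Theorem \ref{tech}. Then $\theta n\le|X|=K^{160}\le n$. The rows of $S$ outside $X$ form a matrix of psd rank at most $f(n-|X|)$. By Lemma \ref{hull}, the rows in $X$ form a matrix of psd rank at most $\rk(Q)$, where $Q$ is the convex hull of the vertices in $X$.

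An edge of $Q$ which joins consecutive vertices of one of the intervals of $X$ is an edge of $P$ with index in $X$. The corresponding columns of the slack matrix of $Q$ have psd rank at most $C_0K^{40}\le C_0n^{1/4}$. There are at most $K^{152}\le n/K^8$ other edges of $Q$. By transposition, their columns have psd rank at most $f(K^{152})$. Therefore
\begin{align*}
\rk(S)&\le f(n-|X|)+C_0n^{1/4}+f(K^{152})\\
&\le\bigl(C(1-\theta)^{1/4}+C_0+CK^{-2}\bigr)n^{1/4}\\
&\le\bigl(C(1-2\delta)+C\delta+C\delta\bigr)n^{1/4}=Cn^{1/4}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from Theorem \ref{main}, from \eqref{lower} and from the bound $\xc(P)\ge\sqrt{2n}$ of \cite{FRT}. The upper bound in (ii) is the inequality $f(n)\le Cn^{1/4}$ just proved, applied to the matrix or to its transpose. For the lower bound, pad the slack matrix of a generic polygon with $\min\{p,q\}$ vertices with zeros and use \eqref{lower}.
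\end{proof}

\end{document}
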